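# Exact learning of $k$-term DNF in time $\mathrm{poly}(n)\cdot 2^{\tilde O(k^{1/3})}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that $k$-term DNF formulas on $n$ variables can be learned exactly, with membership and equivalence queries, in expected time $\mathrm{poly}(n)\cdot 2^{O(k^{1/3}\log^{10/3}k)}$. This improves the bound $\mathrm{poly}(n)\cdot 2^{\tilde O(\sqrt k)}$ of Alman, Nadimpalli, Patel and Servedio. It raises the number of terms that can be learned in polynomial time from about $\log^2 n$ to about $\log^3 n$.

## 1. Introduction

In Angluin's model of exact learning [Ang88], a learner has two kinds of access to an unknown $f:\{0,1\}^n\to\{0,1\}$. A *membership query* returns $f(x)$ for a chosen $x$. An *equivalence query* on a hypothesis $h$ either confirms that $h\equiv f$ or returns a *counterexample*, a point where $h$ and $f$ differ.

### Previous results

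For DNF formulas with at most $k$ terms, the known running times are as follows.

| Running time | Source |
|---|---|
| $n^{O(k)}$, without membership queries | Valiant [Val84] |
| $\mathrm{poly}(n)\cdot2^{O(k)}$ | Blum and Rudich [BR95]; see also [Bsh95] |
| $2^{O(n^{1/3}\log k\log n)}$, without membership queries | Klivans and Servedio [KS04] |
| $\mathrm{poly}(n)\cdot2^{\tilde O(\sqrt k)}$, randomized | Alman, Nadimpalli, Patel and Servedio [ANPS25a] |

To our knowledge, the minimum of the last two bounds is the state of the art.

### The new result

**Theorem 1.** There is a randomized algorithm that, given $n$, $k\ge2$, and membership and equivalence queries to a DNF $f$ with at most $k$ terms, outputs a hypothesis equivalent to $f$. Its expected running time is
$$\mathrm{poly}(n)\cdot 2^{O(k^{1/3}\log^{10/3}k)}.$$
Its expected number of equivalence queries is $2^{O(k^{1/3}\log^{10/3}k)}$, independent of $n$.

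Counterexamples may be chosen adaptively. As in [ANPS25a], hypotheses need not be DNFs. They can be evaluated without queries within the stated time.

In particular, DNFs with $O(\log^3n/(\log\log n)^{10})$ terms are learnable in polynomial time. Up to logarithmic factors, the best known exponent drops from $\min(k^{1/2},n^{1/3})$ to $\min(k,n)^{1/3}$. By the standard simulation of equivalence queries [Ang88], the improvement carries over to distribution-free PAC learning with membership queries.

### The idea

The algorithm of [ANPS25a] finds a *stem* for each term, meaning all but $2k$ of its literals. It handles the missing literals with a polynomial of degree $\tilde O(\sqrt k)$. These literals may be spread over about $k^2$ variables, so applying a $2^{\tilde O(n^{1/3})}$ algorithm at this point does not help. We would like instead to find a *window* of only $\tilde O(k)$ literals that contains a term.

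Starting from a positive example $x$, we can find such a window, but perhaps for the wrong term (Lemma 7). The window contains all of some term $B$ except for a small *patch* $\rho\subseteq B$, and $x$ need not satisfy $\rho$. Progress is therefore possible on the function "overwrite the input by $\rho$, then apply $f$", though not necessarily on $f$.

We learn all these patched functions simultaneously. A negative point cannot be made positive by each of $k+1$ disjoint patches. So if we predict that more than $k$ disjoint patches make $x$ positive, we predict $f(x)=1$. Otherwise a set of $\tilde O(k)$ variables meets every predicted patch. Freezing those variables forces the window procedure to find a patch on which our prediction was wrong, and this gives progress.

### Credit for ingredients

- Stems, protected variables, the sweep in Lemma 10 and the noise test in Lemma 11 come from [BR95, ANPS25a]. We give a new analysis showing that the sweep succeeds with probability $1/k$, where [ANPS25a] proved $2^{-\tilde O(\sqrt k)}$.
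- The greedy walks of Lemma 5 are those of Bshouty's monotone theory [Bsh95].
- Recovering a term from the literals common to several positive points appears in [DDS15, ANPS25b].
- Inside a window, we intersect a few sampled examples and use a low-degree polynomial on a Hamming ball. This is the idea of Chen, Patel and Servedio [CPS25] for agnostic PAC learning of conjunctions in time $2^{\tilde O(n^{1/3})}$, a bound also obtained by Diakonikolas, Kane and Ren [DKR25]. We prove the online version that we need.

The only nonelementary result we import is Fact 8.

## 2. Preliminaries and outline

A *term* is a set of literals on distinct variables. Its set of variables is $\operatorname{var}(B)$. For a point $x$, let $\operatorname{lit}(x)$ be the set of the $n$ literals that $x$ satisfies. For a term $\rho$, let $x|\rho$ be $x$ overwritten on $\operatorname{var}(\rho)$ so as to satisfy $\rho$. Every target comes with a fixed representation by at most $k$ terms, unknown to the learner. Put
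$$w=\lceil 10k\ln(10k)\rceil,$$
and call a term *short* if it has at most $w$ literals.

A *learner* maintains a hypothesis and receives counterexamples from an adversary. After each one it updates, using membership queries and fresh randomness, or it *gives up*. The adversary sees the whole past and may stop at any time. A counterexample $x$ is *positive* if $f(x)=1$ and *negative* otherwise.

An **$M$-learner** has the following two properties for every $k$-term target.

1. On every run it gives up by the $M$-th counterexample, if it receives that many. Its total time is $\mathrm{poly}(n,k,M)$, as is the time to evaluate any of its hypotheses without queries.
2. Against every adversary, it gives up with probability at most $1/2$.

A **promise $M$-learner** is defined in the same way, except that property 2 is required only for adversaries whose positive counterexamples each satisfy a short term of the target.

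Either kind of learner can be *amplified*. Restarting when it gives up, for $s$ attempts in total, replaces $M$ by $sM$ and $1/2$ by $2^{-s}$.

We prove three propositions.

**Proposition 2 (core).** For $n=k^2w$ there is a promise $M$-learner with $M=2^{O(k^{1/3}\log^{10/3}k)}$.

**Proposition 3 (removing the promise).** A promise $M$-learner for $n$ variables yields a $k^{O(1)}M$-learner for $n$ variables.

**Proposition 4 (reducing the number of variables).** An $M$-learner for $k^2w$ variables yields a promise $k^{O(1)}M$-learner for any number of variables.

*Proof of Theorem 1.* Apply Propositions 2, 3 and 4, and then Proposition 3 again. This gives an $M$-learner for $n$ variables with $M=2^{O(k^{1/3}\log^{10/3}k)}$. Run it against the equivalence oracle, restarting whenever it gives up. An attempt that does not give up ends with a hypothesis confirmed by the oracle. The expected number of attempts is at most 2. ∎

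### Greedy walks

The procedure $\mathrm{Walk}(y,a)$ starts at $y$. While some coordinate in which the current point differs from $a$ can be flipped without changing the value of $f$, it flips one such coordinate. It then returns the current point. This takes $O(n^2)$ membership queries. Every coordinate of the output agrees with $y$ or with $a$.

**Lemma 5.** Let $y'=\mathrm{Walk}(y,a)$ and $\Delta=\{i:y'_i\ne a_i\}$.

- (a) If $f(y)=1$, then $\Delta\subseteq\operatorname{var}(B)$ for every term $B$ of $f$ satisfied by $y'$.
- (b) If $f(y)=0$, then $|\Delta|\le k$, and $\Delta$ meets $\operatorname{var}(B)$ for every term $B$ of $f$ satisfied by $a$.

*Proof.* Flipping any $i\in\Delta$ in $y'$ changes the value of $f$. This gives (a).

In case (b), each $i\in\Delta$ is the only variable on which $y'$ falsifies some term. Different $i$ need different terms, so $|\Delta|\le k$. A term satisfied by $a$ is falsified by $y'$, so one of its variables lies in $\Delta$. ∎

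## 3. The core learner: proof of Proposition 2

In this section $n=k^2w$, so $\log n=O(\log k)$. Set
$$J=\lceil\log_2(200n)\rceil,\qquad \ell=\lceil\log_{4/3}(100Jk^2)\rceil,\qquad L=J\ell,$$
$$w'=\lceil 8w\ln(100k)\rceil,\qquad m=(k+1)L+w',\qquad N=k(2n+1)^L.$$
Thus $L=O(\log^2k)$, $m=O(k\log^2k)$ and $\log N=O(\log^3k)$.

### 3.1 Patches and windows

A *patch* is a term with at most $L$ literals, possibly empty. A *goal* is a pair $(\rho,A)$, where $\rho$ is a patch contained in a term $B$ of $f$ and $A=B\setminus\rho$. There are at most $N$ patches and at most $N$ goals. Every goal satisfies
$$y\text{ satisfies }A\quad\Longrightarrow\quad f(y|\rho)=1. \tag{1}$$

**Lemma 6.** If $f(z)=0$ and $\rho_1,\dots,\rho_{k+1}$ are patches on pairwise disjoint sets of variables, then $f(z|\rho_i)=0$ for some $i$.

*Proof.* Otherwise there are $i\neq j$ such that $z|\rho_i$ and $z|\rho_j$ satisfy the same term. The point $z$ falsifies a literal of that term, and the variable of this literal must occur in both patches. ∎

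**Lemma 7 (window lemma).** There is a randomized polynomial-time procedure $\mathrm{Window}(x,R)$ which, given a point $x$ and a set $R\subseteq[n]$ with $|R|\le kL$, returns a term $C\subseteq\operatorname{lit}(x)$ with $|C|\le m$. If $x$ satisfies a short term of $f$, then with probability at least $1/2$ some term $B$ of $f$ satisfies
$$|B\setminus C|\le L\qquad\text{and}\qquad\operatorname{var}(B\setminus C)\cap R=\emptyset. \tag{2}$$

*Proof.* All points in the procedure agree with $x$ on $R$. Obtain $y^0$ from $x$ by flipping each coordinate outside $R$ independently with probability $1/(4w)$. Independently, let $a^1,\dots,a^J$ be uniformly random outside $R$.

If $f(y^0)=0$, return $\emptyset$. Otherwise put
$$y^j=\mathrm{Walk}(y^{j-1},a^j)\quad(1\le j\le J),\qquad C=\operatorname{lit}(x)\cap\bigcap_{j=1}^J\operatorname{lit}(y^j).$$
Return $C$ if $|C|\le m$, and $\emptyset$ otherwise.

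For a term $B$, write $B^\circ$ for its literals on variables outside $R$. Consider the following five events, in which $B,B'$ range over all terms of $f$.

- **E0.** $f(y^0)=1$. This fails with probability at most $1/4$, since $x$ satisfies a short term.
- **E1.** Every literal outside $R$ is falsified by some $a^j$. This fails with probability at most $2n2^{-J}\le0.01$.
- **E2.** Whenever $|B^\circ|>w'$, some literal of $B$ is falsified by both $y^0$ and $a^1$. Each literal of $B^\circ$ has this property independently with probability at least $1/(8w)$. So E2 fails with probability at most $k(1-\frac1{8w})^{w'}\le0.01$.
- **E3.** Whenever $|B^\circ\setminus\operatorname{lit}(x)|>\ell$, some literal of $B$ is falsified by both $y^0$ and $a^1$. Each literal of $B^\circ\setminus\operatorname{lit}(x)$ has this property independently with probability at least $1/4$. So E3 fails with probability at most $k(3/4)^\ell\le0.01$.
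- **E4.** Whenever $2\le j\le J$ and $|B^\circ\setminus B'|>\ell$, some literal of $B^\circ\setminus B'$ is falsified by both $a^{j-1}$ and $a^j$. This fails with probability at most $Jk^2(3/4)^\ell\le0.01$.

All five hold with probability greater than $1/2$. Assume that they do. For $1\le j\le J$, let $B_j$ be any term of $f$ satisfied by $y^j$, and put $B_0=\operatorname{lit}(x)$. For $j\ge1$ we have two facts.

- (i) Every literal of $B_j$ is satisfied by $y^{j-1}$ or by $a^j$.
- (ii) Every literal satisfied by $y^j$ belongs to $B_j$ or is satisfied by $a^j$. This is Lemma 5(a).

By (i), E2 and E3, we have $|B_1^\circ|\le w'$ and $|B_1^\circ\setminus B_0|\le\ell$. For $j\ge2$, facts (i) and (ii) show that every literal of $B_j\setminus B_{j-1}$ is satisfied by $a^{j-1}$ or $a^j$. With E4, this gives
$$|B_j^\circ\setminus B_{j-1}|\le\ell\qquad(1\le j\le J). \tag{3}$$

By E1 and (ii), $C^\circ\subseteq B_1^\circ\cup\dots\cup B_J^\circ$. Hence $|C|\le|R|+w'+J\ell\le m$, and $C$ is returned.

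Take $B=B_J$. Its literals on $R$ belong to $C$, because all the points agree on $R$. Every literal common to $B_0,\dots,B_J$ also belongs to $C$. So each literal of $B\setminus C$ lies in some $B_j^\circ\setminus B_{j-1}$, and (3) gives (2). ∎

### 3.2 Perceptrons on Hamming balls

We use the small-error approximate degree of OR, in its symmetrized form.

**Fact 8** (Buhrman, Cleve, de Wolf and Zalka [BCWZ99]). For every integer $t\ge1$ and every $0<\varepsilon\le1/3$, there is a real univariate polynomial $q$ of degree $O(\sqrt{t\log(1/\varepsilon)})$ with $q(0)=1$ and $|q(s)|\le\varepsilon$ for $s=1,\dots,t$.

Set
$$t=\lceil k^{2/3}\log_2^{5/3}k\rceil,\qquad r=1+\lfloor m/t\rfloor,\qquad\varepsilon=\frac1{100Nr}.$$
Let $q$ be given by Fact 8, and let $d$ be the resulting integer bound on its degree. Set
$$F=(m+1)^d,\qquad H=(2^{d+1}F/\varepsilon)^2.$$
Then $r=O(k^{1/3}\log^{1/3}k)$, $\log(1/\varepsilon)=O(\log^3k)$ and $d=O(k^{1/3}\log^{7/3}k)$. Consequently,
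$$\log H+r\log(1/\varepsilon)=O(k^{1/3}\log^{10/3}k). \tag{4}$$

Let $D$ be a term with $|D|\le m$. Let $\mathrm{Ball}(D)$ be the set of points that falsify at most $t$ literals of $D$. For each $I\subseteq D$ with $|I|\le d$, let $\phi_I(y)$ be 1 if $y$ falsifies every literal of $I$, and 0 otherwise. The vector $\phi(y)$ has at most $F$ coordinates, and $\phi_\emptyset\equiv1$.

A *perceptron on $D$* holds a vector $v$, initially zero. It *fires* at $y$ if $y\in\mathrm{Ball}(D)$ and $\langle v,\phi(y)\rangle>0$. Two kinds of update are allowed.

- A *promotion*, at a point $y\in\mathrm{Ball}(D)$ where it does not fire, adds $\phi(y)$ to $v$.
- A *demotion*, at a point $y$ where it fires, subtracts $\phi(y)$ from $v$.

The next lemma does not assume that the updates are consistent with any classifier.

**Lemma 9.** Suppose a perceptron on $D$ undergoes at most $H$ promotions.

- (a) It undergoes at most $3H$ demotions.
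- (b) If $A\subseteq D$ and no demotion point satisfies $A$, then at most $5\varepsilon H$ promotions occur at points satisfying $A$.

*Proof.* Suppose there have been $\nu_+$ promotions and $\nu_-$ demotions, and put $\nu=\nu_++\nu_-$. Each update increases $\|v\|^2$ by at most $F$, since the cross term is nonpositive. Hence
$$(\nu_+-\nu_-)^2=v_\emptyset^2\le\|v\|^2\le\nu F.$$
If $\nu_->3H$, then $\nu_--\nu_+>2H$ and $\nu_--\nu_+\ge\nu/2$. The left side then exceeds $\nu H\ge\nu F$, a contradiction. This proves (a), and also $\nu\le4H$.

For (b), Newton's formula gives
$$q(s)=\sum_{j\le d}c_j\binom sj,\qquad c_j=\sum_{i=0}^j(-1)^{j-i}\binom ji q(i).$$
In particular $|c_j|\le2^j$ for $j\le t$. Define $\theta_I=c_{|I|}$ if $I\subseteq A$ and $|I|\le\min(d,t)$, and $\theta_I=0$ otherwise. Then $\|\theta\|\le2^d\sqrt F$.

If $y\in\mathrm{Ball}(D)$ falsifies exactly $s$ literals of $A$, then $s\le t$ and $\langle\theta,\phi(y)\rangle=q(s)$. So each of the $\nu_A$ promotions at points satisfying $A$ increases $\langle\theta,v\rangle$ by 1. Every other update changes it by at most $\varepsilon$. Therefore
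$$\nu_A-4\varepsilon H\le\langle\theta,v\rangle\le2^d\sqrt F\cdot\sqrt{4HF}=\varepsilon H.\qquad∎$$

### 3.3 The algorithm

The learner keeps a list of windows called the *pool*, initially empty. A *frame* is an intersection of between 1 and $r$ members of the pool. For every patch $\rho$ and every frame $D$, the learner keeps a perceptron $\Pi_{\rho,D}$ on $D$, created when $D$ first becomes a frame.

A patch $\rho$ is *flagged at $y$* if some $\Pi_{\rho,D}$ fires at $y$. This is the learner's prediction that $f(y|\rho)=1$.

**Hypothesis.** On input $y$, go through the nonempty patches flagged at $y$ in a fixed order. Greedily choose a maximal family $\mathcal G(y)$ of them with pairwise disjoint sets of variables. Set
$$h(y)=1\iff\text{the empty patch is flagged at }y,\ \text{ or }\ |\mathcal G(y)|>k.$$

**On a negative counterexample $z$.** Use membership queries to find a patch $\rho$ flagged at $z$ with $f(z|\rho)=0$. If the empty patch is flagged, it qualifies. Otherwise Lemma 6 supplies such a patch in $\mathcal G(z)$. Demote, at $z$, one perceptron $\Pi_{\rho,D}$ that fires there.

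**On a positive counterexample $x$.** Perform the following steps, which we call a *round*.

1. Let $R$ be the set of variables occurring in $\mathcal G(x)$. Since $h(x)=0$, we have $|R|\le kL$. Compute $C=\mathrm{Window}(x,R)$.
2. Promote at $x$ every perceptron whose ball contains $x$ and which does not fire at $x$.
3. With probability $p=1/(\varepsilon H)$, using a fresh coin, add $C$ to the pool.

Give up after completing $H$ rounds, or as soon as the pool has more than $10/\varepsilon$ members.

### 3.4 Analysis

**Resources.** There are at most $N(10/\varepsilon+2)^r$ perceptrons. Each is promoted at most $H$ times, so by Lemma 9(a) it is demoted at most $3H$ times. Every negative counterexample causes a demotion. The total number of counterexamples is therefore at most
$$H+3HN(10/\varepsilon+2)^r=2^{O(k^{1/3}\log^{10/3}k)},$$
by (4). The time for an update or an evaluation of $h$ has a bound of the same form. These bounds do not use the promise.

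**Probability of giving up.** Now assume the promise. Call a round *successful* if (2) holds for some term $B$ of $f$. Conditioned on the past, each round is successful with probability at least $1/2$.

In a successful round, take the first such $B$ and *charge* the round to the goal
$$(\rho,A)=(B\setminus C,\ B\cap C).$$
Such a round has two properties:
$$A\subseteq C\subseteq\operatorname{lit}(x),\qquad\text{and}\qquad\rho\text{ is not flagged at }x\text{ when the round begins.} \tag{5}$$
The first is immediate. For the second, the empty patch is not flagged because $h(x)=0$. Every nonempty flagged patch meets $R$, by the maximality of $\mathcal G(x)$, whereas $\rho$ avoids $R$ by (2).

Fix a goal $(\rho,A)$. We claim that the expected number of rounds charged to it is at most $6r\varepsilon H$.

For the analysis only, maintain a term $D$, initially undefined. Call a round charged to this goal *near* if $D$ is defined and $x\in\mathrm{Ball}(D)$. Otherwise call it *far*. Whenever a far round adds its window $C$ to the pool, assign $D\leftarrow D\cap C$, or $D\leftarrow C$ if $D$ was undefined.

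By (5), $A\subseteq D$ whenever $D$ is defined. The first assignment gives $|D|\le m$. Each later assignment removes more than $t$ literals, because $C\subseteq\operatorname{lit}(x)$ and $x\notin\mathrm{Ball}(D)$. Thus there are at most $r$ assignments, and $D$ is always a frame.

*Far rounds.* Whether a round is a far round charged to this goal is determined before the coin in step 3 is tossed. Each such round causes an assignment with probability $p$. Their expected number is therefore at most $r/p=r\varepsilon H$.

*Near rounds.* By (5), in a near round $x$ satisfies $A$ and $\Pi_{\rho,D}$ does not fire at $x$. So this perceptron is promoted at a point satisfying $A$. It is only ever demoted at points $z$ with $f(z|\rho)=0$, and by (1) these do not satisfy $A$. Lemma 9(b) allows at most $5\varepsilon H$ near rounds for each of the at most $r$ values of $D$.

This proves the claim. Let $X$ be the total number of rounds. Summing over all goals,
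$$\tfrac12\,\mathbb E[X]\le\mathbb E[\text{number of successful rounds}]\le6Nr\varepsilon H=0.06H.$$
By Markov's inequality, the learner completes $H$ rounds with probability at most $0.12$.

The expected number of insertions into the pool is at most $pH=1/\varepsilon$. So the pool overflows with probability at most $0.1$. The learner therefore gives up with probability at most $0.22$, which proves Proposition 2. ∎

## 4. Removing the promise: proof of Proposition 3

Here $n$ is arbitrary. A *stem* of a term $T$ is a term $\sigma\subseteq T$ with $|T\setminus\sigma|\le2k$.

**Lemma 10.** There is a randomized polynomial-time procedure which, given $x$ with $f(x)=1$, outputs at most $k$ terms. With probability at least $1/k$, one of them is a stem of a term of $f$ satisfied by $x$.

*Proof.* Start with $y=x$ and process the coordinates in uniformly random order. Flip each one if doing so keeps $f(y)=1$.

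Call a coordinate *sensitive* if flipping it in the current $y$ makes $f$ zero. Let $S$ initially be the set of sensitive coordinates. After every step, add all currently sensitive coordinates to $S$. For each of the first $k$ distinct values of $S$, output the literals of $\operatorname{lit}(x)$ on $S$.

For the analysis, form a set $P$ by choosing, from each term not satisfied by $x$, one variable on which $x$ falsifies it. A state of the process is *clean* if no coordinate in $P$ has been flipped.

In a clean state, call the terms satisfied by $y$ *live*. They are exactly the terms satisfied by $x$ that contain no flipped variable, and there is at least one. Let $U$ be the set of variables occurring in every live term. Let $Q$ be the set of variables outside $P$ that occur in some but not all live terms. While the state remains clean, the set of live terms shrinks and $U$ grows.

Every sensitive coordinate lies in $U$. Conversely, every $i\in U\setminus P$ is sensitive. Indeed, flipping $i$ gives a point that agrees with $x$ on $P$ and differs from $x$ on a variable of every term that $x$ satisfies. Hence in a clean state
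$$U\setminus P\subseteq S\subseteq U. \tag{6}$$
Also, no coordinate in $Q$ has been processed. A processed coordinate was either flipped, and so occurs in no live term, or was sensitive, and so lies in $U$.

Call a clean state *good* if some live term $T$ has at most $k$ variables in $Q$. By (6), the literals of $x$ on $S$ then form a stem of $T$, because $\operatorname{var}(T)\setminus S\subseteq Q\cup P$.

This stem is among the outputs. By (6), each change of $S$ while the state is clean either adds an element of $P$ or coincides with the loss of a live term. If $x$ satisfies $b_0$ terms, there are at most $|P|+b_0-1\le k-1$ such changes.

It remains to prove that, from a clean state with $b$ live terms, a good state is reached with probability at least $1/b$. We induct on the number $e$ of unprocessed coordinates. There is nothing to prove if the state is good. This includes the case $e=0$, since then $Q=\emptyset$.

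Suppose the state is not good. For $i\in Q$, let $b_i<b$ be the number of live terms containing $i$. Then $\sum_{i\in Q}b_i\ge bk$. Consider the next coordinate $i$, which is uniform among the unprocessed ones.

- If $i\in Q$, it is flipped, leaving a clean state with $b-b_i$ live terms. The success probability is at least $\frac1{b-b_i}\ge\frac1b+\frac{b_i}{b^2}$.
- If $i\notin P\cup Q$, the state stays clean with the same live terms. The success probability is at least $\frac1b$.
- If $i\in P$, the success probability is at least $0$.

Averaging gives a success probability of at least
$$\frac1b+\frac1e\left(\sum_{i\in Q}\frac{b_i}{b^2}-\frac{|P|}b\right)\ge\frac1b.\qquad∎$$

**Lemma 11.** Given a point $x$, a $k$-term DNF $g$ and $0<\eta<1/2$, there is a test using $O(\log(1/\eta))$ membership queries to $g$ which, except with probability $\eta$:

- accepts if $x$ satisfies a term of $g$ with at most $2k$ literals;
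- rejects if $x$ satisfies no short term of $g$.

*Proof.* Flip each bit of $x$ independently with probability $1/(10k)$ and query $g$. In the first case the answer is 1 with probability at least $4/5$.

In the second case, a term falsified by $x$ becomes satisfied with probability at most $1/(10k)$. A term satisfied by $x$ stays satisfied with probability at most $(1-\frac1{10k})^w\le\frac1{10k}$. So the answer is 1 with probability at most $1/10$. Repeat and take the majority. ∎

*Proof of Proposition 3.* For a term $\sigma$, let $f_\sigma(y)=f(y|\sigma)$. This is a DNF whose terms are the sets $B\setminus\sigma$, for those terms $B$ of $f$ that are consistent with $\sigma$. One query to $f$ answers a query to $f_\sigma$.

Put $K=k^2\lceil k\ln(10k)\rceil$. Maintain a list of terms $\sigma$, initially empty. For each entry, run a copy of the promise learner on $f_\sigma$, amplified to give up with probability at most $1/(10K)$. Each copy receives at most $M'=O(M\log k)$ counterexamples. If its hypothesis is $h_\sigma$, our hypothesis is
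$$h=\bigvee_\sigma(\sigma\wedge h_\sigma).$$

A negative counterexample satisfies some $\sigma\wedge h_\sigma$. It is therefore a counterexample for that copy, and we pass it on.

Given a positive counterexample $x$, run the test of Lemma 11 on $(x,f_\sigma)$ for every listed $\sigma$ that $x$ satisfies.

- If some test accepts, pass $x$ to one corresponding copy. It is a counterexample there, since $h_\sigma(x)=0$ and $f_\sigma(x)=1$.
- Otherwise *extend the list*: run Lemma 10 on $x$ independently $\lceil k\ln(10k)\rceil$ times, and append all the outputs.

Give up if any copy gives up or if a $(k+1)$-st extension is required. The list then has at most $K$ entries, and there are at most $M''=KM'+k+1=k^{O(1)}M$ counterexamples. Use $\eta=1/(10KM'')$ in the tests. The running time is polynomial in $n,k,M$.

Each of the following three bad events has probability at most $1/10$.

1. Some test errs. There are at most $KM''$ tests.
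2. Some extension fails to produce a stem of a term satisfied by its $x$. There are at most $k$ extensions, and each fails with probability at most $1/(10k)$.
3. Some copy gives up before any test has erred. Until a test errs, every copy receives only counterexamples that obey its promise.

Suppose none of these occurs. If $x$ satisfies a term $T$ that has a listed stem $\sigma$, then $x$ satisfies both $\sigma$ and the term $T\setminus\sigma$ of $f_\sigma$. The latter has at most $2k$ literals, so the test accepts and there is no extension.

Thus each extension supplies a stem for a term that previously had none. After $k$ extensions every term has a listed stem, and no further extension is required. So the learner does not give up. ∎

## 5. Reducing the number of variables: proof of Proposition 4

Maintain a set $V\subseteq[n]$, initially empty, and work in phases. At the start of each phase, draw a fresh uniform $u\in\{0,1\}^n$. For a point $y$, let $\hat y$ agree with $y$ on $V$ and with $u$ elsewhere. Then $g(y_V)=f(\hat y)$ is a $k$-term DNF on $V$.

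Start a new copy of the given learner on $g$, padding its inputs to length $k^2w$ with dummy variables. Amplify it to give up with probability at most $1/(10(kw+1))$. Our hypothesis at $y$ is this copy's hypothesis at $y_V$.

On a counterexample $y$, query $f(\hat y)$.

- If $f(\hat y)=f(y)$, then $y_V$ is a counterexample for the copy. Pass it on.
- Otherwise, let $z$ be the negative point and $a$ the positive point among $y,\hat y$. Let $\Delta$ be the set of coordinates where $\mathrm{Walk}(z,a)$ differs from $a$. *Enlarge* $V$ to $V\cup\Delta$ and start a new phase.

Give up if a copy gives up or if a $(kw+1)$-st enlargement is required. By Lemma 5(b), $|\Delta|\le k$, so $|V|\le k^2w$ throughout. There are at most $kw+1$ phases. This gives $k^{O(1)}M$ counterexamples and running time polynomial in $n,k,M$.

Call a phase *bad* if some term of $f$ has more than $w$ literals outside $V$ and $u$ satisfies all of them. Some phase is bad with probability at most $(kw+1)k2^{-w}<1/10$. Some copy gives up with probability at most $1/10$.

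Assume that neither happens and that the promise holds. At each enlargement, $a$ satisfies a term $B$ with at most $w$ variables outside $V$. If $a=y$, this follows from the promise. If $a=\hat y$, it holds because the phase is not bad.

By Lemma 5(b), $\Delta$ meets $\operatorname{var}(B)$. Also $\Delta\cap V=\emptyset$, since $z$ and $a$ agree on $V$. Every enlargement therefore strictly decreases the nonnegative integer
$$\sum_{B\text{ a term of }f}\min\bigl(w,\ |\operatorname{var}(B)\setminus V|\bigr).$$
This integer is initially at most $kw$. Hence a $(kw+1)$-st enlargement is never required, and the learner does not give up. ∎

This completes the proof of Theorem 1.

## 6. Concluding remark

We prove no lower bound. At $k=n$, Theorem 1 matches the Klivans–Servedio bound up to logarithmic factors in the exponent. Replacing $1/3$ by a smaller constant would therefore give a $2^{n^{1/3-\Omega(1)}}$-time algorithm for $n$-term DNF on $n$ variables. To our knowledge, no such algorithm is known, with or without membership queries.
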